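# A cocompactly cubulated group that is not hierarchically hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit compact nonpositively curved square complex whose fundamental group does not embed in any hierarchically hyperbolic group and is not quasi-isometric to any hierarchically hyperbolic space. This answers a question of Behrstock, Hagen and Sisto. The group is presented by twisted commutations, as in Genevois's quandle products, but the twisting runs around a cycle instead of down a partial order.

## 1. Introduction

Behrstock, Hagen and Sisto introduced hierarchically hyperbolic spaces and groups (HHSs and HHGs) as a common framework for mapping class groups and cubical groups. They asked whether every group acting properly and cocompactly on a CAT(0) cube complex is an HHG [BHS2, Question A].

The answer is yes when the complex has an invariant factor system. This covers virtually compact special groups [BHS1] and the wider classes treated by Hagen and Susse [HS]. The strongest negative result is due to Shepherd [Sh], who built cocompact cubulations with no factor system. His first group is nevertheless an HHG, and he left the status of his second undecided. To my knowledge the question has remained open. Some CAT(0) groups are known not to be HHGs, such as the (3,3,3) triangle group [PS], but that group is not cocompactly cubulated.

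Let $G$ have the 14 generators $p_i,q_i,s_i,t_i,a_i,b_i$ $(i\in\mathbb Z/2)$ and $u,v$, with the following 39 relations, where $i,j\in\mathbb Z/2$.

- **(R1)** $s_jp_i=p_{i+j}s_j$, $\ t_jp_i=p_it_{i+j}$, $\ t_jq_i=q_{i+j}t_j$, $\ s_jq_i=q_is_{i+j}$.
- **(R2)** $a_i$ commutes with $s_j$ and $t_j$.
- **(R3)** Each of $b_0,b_1,u$ commutes with each of $p_0,q_0,a_0,a_1$.
- **(R4)** $uq_1=q_1v$ and $va_i=b_iv$.

Let $X$ be the universal cover of the presentation complex.

**Theorem.** *The complex $X$ is a CAT(0) square complex on which $G$ acts freely and cocompactly. Moreover:*

- **(A)** *No finite-index subgroup of $G$ is isomorphic to a subgroup of an HHG.*
- **(B)** *$G$ is not quasi-isometric to any HHS.*
- **(C)** *The crossing graph of $X$ has infinite chromatic number. Equivalently, $X$ does not embed isometrically in a finite product of trees.*
- **(D)** *No acylindrical action of $G$ on a hyperbolic space makes all generalised loxodromic elements loxodromic. In particular, $G$ has no largest acylindrical action.*

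Parts (A) and (B) are the main results, and each answers the question negatively. Bounded-degree complexes with the property in (C) were found by Chepoi–Hagen [CH], and in dimension two by Davies–Petyt [DP]. The new point in (C) is cocompactness. Shepherd [Sh] suggested looking for a cubulated group as in (D), and showed that his candidate does have a largest acylindrical action.

**Method and credit.** The construction borrows the sliding of a factor from Genevois's paper [Ge]. There, twisted commutations $\alpha\beta=\beta(\beta*\alpha)$ are the squares of a (quasi-)median Cayley graph. A factor group can then be slid along a hyperplane, changing its name but not its structure.

Every relation of $G$ is a twisted commutation, and the factor we slide is $\langle a_0,a_1\rangle$. In [Ge] a partial order governs which letters twist which. Here there is no such order: in (R1), $s$ twists $p$, which twists $t$, which twists $q$, which twists $s$. In dimension two the median geometry survives, and the cycle lets us rewrite arbitrarily long words at will.

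The relations (R1) are in the spirit of complete square complexes [Wi] and affine bireversible automata [BDR]. Attaching further pieces to such a complex follows Shepherd. Lemma 2.4 adapts Burling's colouring argument [Bu]. The use of asymptotic cones to make flats quasiconvex follows Fioravanti–Sisto [FS].

## 2. The group

We identify $G$ with the vertex set of $X$, with the word metric $d$. Put

$$F=\langle a_0,a_1\rangle,\quad B=\langle b_0,b_1\rangle,\quad H=\langle p_0,q_0,F\rangle,\quad S=\langle s_0,s_1,t_0,t_1\rangle,$$

$$P=\langle H,p_1,q_1,S\rangle,\qquad x=p_0q_0,\qquad y=p_0q_1 .$$

Call the letters $p_i,q_i,a_i$ and their inverses *horizontal*.

**Lemma 2.1.**

1. $X$ is CAT(0).
2. $F$, $H$ and $B$ are free on the given generators and span convex trees. The subgroup $H\times B$ spans a convex product of trees.
3. $P$ spans a convex product of two trees. Its horizontal factor $T$ has vertex set $P/S$.
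4. Every path labelled $a_0^{-N}p_0q_1b_0^N$ is convex.

*Proof.* A relation $\alpha\beta=\gamma\delta$ contributes the edges $\{\alpha,\gamma\}$, $\{\alpha^{-1},\beta\}$, $\{\beta^{-1},\delta^{-1}\}$ and $\{\gamma^{-1},\delta\}$ to the vertex link. So the link has the following edges, each occurring once:

- each horizontal letter is joined to each $s_j^{\pm1}$ and $t_j^{\pm1}$;
- each of $p_0^{\pm1},q_0^{\pm1},a_i^{\pm1}$ is joined to each $b_j^{\pm1}$ and to $u^{\pm1}$;
- $\{u^{\pm1},q_1\}$, $\{v^{\pm1},q_1^{-1}\}$, $\{v^{-1},a_i^{\pm1}\}$ and $\{v,b_i^{\pm1}\}$.

Every edge other than $\{v,b_i^{\pm1}\}$ has exactly one horizontal endpoint. Also $v$ and $b_i^{\pm1}$ have no common neighbour. Hence the link is simple and triangle-free, and Gromov's criterion gives (1).

The subpresentations in (2) and (3) have links that are full subgraphs, so they map to $X/G$ by local isometries. For $H\times B$ and $P$ these links are complete bipartite, so the universal covers are products of trees. In (4), the path is reduced and no two consecutive edges span a square. ∎

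**Lemma 2.2.** *For any two words $z_1\cdots z_n$ and $z'_1\cdots z'_n$ in $\{x,y\}$, there is $\sigma\in S$ with $\sigma z_1\cdots z_k\in z'_1\cdots z'_kS$ for all $0\le k\le n$.*

*Proof.* For $c\in(\mathbb Z/2)^{2n}$, let $w_k(c)$ be the prefix of length $k$ of $p_{c_1}q_{c_2}p_{c_3}q_{c_4}\cdots$. Pushing a letter through this word with (R1) gives

$$s_jw_k(c)\in w_k(\mathsf S_jc)S,\qquad t_jw_k(c)\in w_k(\mathsf T_jc)S .$$

Here $\mathsf S_j$ fixes the even coordinates and adds $j+\sum_{i<k,\ i\text{ even}}c_i$ to each odd coordinate $c_k$. The map $\mathsf T_j$ is the same with the parities exchanged. It suffices to show that these affine involutions generate a transitive group.

The translations in that group form a subspace $Z$, invariant under the linear maps $\mathsf S_0$ and $\mathsf T_0$. It contains $(1,0,1,0,\dots)$, which is the translation $\mathsf S_1\mathsf S_0$.

Suppose $z\in Z$ is supported on coordinates of one parity, with first nonzero coordinate $k<2n$. Take $\mathsf T_0z-z$ if $k$ is odd, and $\mathsf S_0z-z$ if $k$ is even. This vector of $Z$ is supported on the other parity, with first nonzero coordinate $k+1$. By induction $Z$ contains a basis. ∎

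Write ${}^gK=gKg^{-1}$ and $F_i={}^{x^i}F$. A *lamp* is a conjugate of $F$. A *stack* is a sequence of lamps that is empty or simultaneously conjugate to some $(F_0,\dots,F_n)$. Prefixes of stacks are stacks, and every stack can be extended.

Since $S$ centralises $F$, Lemma 2.2 shows that

$$(F,\ {}^{z_1}F,\ {}^{z_1z_2}F,\ \dots,\ {}^{z_1\cdots z_n}F)\ \text{ is a stack for all }z_i\in\{x,y\}.\tag{1}$$

**Lemma 2.3.** *Suppose the concatenation $IJ$ is a stack, with $I$ and $J$ nonempty. Then there is a lamp $L$, commuting with every lamp of $J$, such that $IL$ is a stack.*

*Proof.* Let $I$ and $J$ have lengths $m$ and $k$, and put $e=x^{m-1}y$. By (1), we may conjugate so that

$$I=(F_0,\dots,F_{m-1}),\qquad J=({}^eF_0,\dots,{}^eF_{k-1}).$$

The subgroup $L={}^eB$ commutes with the lamps of $J$, because $B$ centralises $H$. Now $u$ centralises $H$, $ue=ev$, and ${}^vF=B$. So $u$ conjugates the stack $(I,{}^eF)$ to $IL$. ∎

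**Lemma 2.4.** *Let $\mathcal P$ be a poset with a bounded, strictly increasing function $\mathrm{ht}:\mathcal P\to\mathbb N$. Let $\Theta$ map nonempty finite sequences of lamps to $\mathcal P$, with $\Theta(I)\le\Theta(J)$ whenever $I$ is a subsequence of $J$. Then there are a sequence $J$ and a lamp $L$, commuting with every lamp of $J$, such that $\Theta(L)\le\Theta(J)$.*

*Proof.* Suppose not. We show by induction on $k$ that every stack $I$ extends to a stack $IJ$ with $J$ nonempty and $\mathrm{ht}\,\Theta(J)\ge k$. This contradicts boundedness. The case $k=0$ is clear.

Apply the inductive hypothesis twice to get a stack $IJ_1J_2$ with $\mathrm{ht}\,\Theta(J_i)\ge k$ for $i=1,2$. If $\Theta(J_1J_2)$ differs from $\Theta(J_1)$ or from $\Theta(J_2)$, take $J=J_1J_2$.

Otherwise $\Theta(J_1)=\Theta(J_2)$. Lemma 2.3 gives a stack $IJ_1L$ with $L$ commuting with every lamp of $J_2$. If $\Theta(J_1L)=\Theta(J_1)$, then $\Theta(L)\le\Theta(J_2)$, contrary to assumption. So $J=J_1L$ works. ∎

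**Proof of (C).** For a lamp $L={}^gF$, let $\mathcal H(L)$ be the set of hyperplanes that have points of an $L$-orbit arbitrarily far away on both sides. This does not depend on the orbit. It is exactly the set of hyperplanes crossing the convex 4-regular tree $gF$.

An element centralising $L$ permutes $\mathcal H(L)$ and preserves nesting of halfspaces. It therefore induces an automorphism of this tree commuting with $L$. That automorphism has bounded displacement, so it is trivial. Thus, if a lamp $L'$ commutes with $L$, every hyperplane of $\mathcal H(L)$ contains an $L'$-orbit, and so crosses every hyperplane of $\mathcal H(L')$.

Given a colouring of the hyperplanes with finitely many colours, let $\Theta(I)$ be the set of colours used on $\bigcup_{L\in I}\mathcal H(L)$. Lemma 2.4 produces two crossing hyperplanes of the same colour. For the equivalence with embeddings in products of trees, see [DP, Lemma 2.4]. ∎

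## 3. Facts about hierarchical hyperbolicity

An HHS structure [BHS2, Definition 1.1] has a set of *domains* $U$, uniformly hyperbolic spaces $\mathcal CU$, and projections $\pi_U$ to them. We write $d_U$ and $\operatorname{diam}_U$ for distances and diameters after projection. We treat uniformly bounded subsets of $\mathcal CU$ as points.

Two distinct domains are nested ($\sqsubset$), orthogonal ($\perp$) or transverse. Orthogonality passes to nested domains. Write $U\rightsquigarrow W$ if $U$ is transverse to $W$ or properly nested in $W$. In that case the structure provides a point $\rho^U_W\in\mathcal CW$. For fixed $U$, each $W$ satisfies exactly one of $W\sqsubseteq U$, $W\perp U$ and $U\rightsquigarrow W$.

The *level* of $U$ is the largest cardinality of a nested chain with top element $U$. There is an integer $E$ for which the following hold. All references are to [BHS2].

- **(F1)** The projections are $E$-Lipschitz on the vertex set. Nested chains and pairwise orthogonal sets have at most $E$ elements. (Definition 1.1 and Lemma 2.1.)
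- **(F2)** If $U\rightsquigarrow W$ and $d_U(z,z')>E$, then every geodesic from $\pi_Wz$ to $\pi_Wz'$ passes within $E$ of $\rho^U_W$. (Consistency and bounded geodesic image.)
- **(F3)** For every $C$ there is $N_0$ with the following property. If $d_U(z,z')\ge E$ for $N_0$ distinct domains $U$, then one of them is properly nested in a domain $W$ with $d_W(z,z')>C$. (Lemma 2.5.)
- **(F4)** For every sufficiently large $\theta$, the distance $d(z,z')$ equals the sum of those $d_U(z,z')$ that are at least $\theta$, up to multiplicative and additive constants depending on $\theta$. (Theorem 4.5.)
- **(F5)** Given $U,z,z'$, there is a point $\Psi_U(z,z')$ whose projection to $\mathcal CW$ is within $E$ of $\pi_Wz$ if $W\sqsubseteq U$, of $\pi_Wz'$ if $W\perp U$, and of $\rho^U_W$ if $U\rightsquigarrow W$. (Standard product regions, Section 5.)
- **(F6)** There is a coarse median $\mu$ of finite rank such that each $\pi_U\mu(z_1,z_2,z_3)$ is within $E$ of a centre of the triangle with vertices $\pi_Uz_i$. (Theorem 7.3.)

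In an HHG, the group acts on the domains, preserving the relations. It also acts by isometries $\mathcal CU\to\mathcal C(gU)$, compatibly with the projections and the points $\rho^U_W$. We use two further results about HHGs.

- **(G1)** Every subgroup $K$ has a finite set $\mathcal E(K)$ of pairwise orthogonal domains, each with $\pi_W(K)$ unbounded, such that every $U$ with $\pi_U(K)$ unbounded is nested in one of them [PS, Theorem 5.1].
- **(G2)** If $g$ has infinite order, then $\mathrm{Big}(g)=\{U:\pi_U\langle g\rangle\text{ is unbounded}\}$ is finite. A power of $g$ is loxodromic on $\mathcal CU$ for each $U\in\mathrm{Big}(g)$. Moreover $\sup_{U\notin\mathrm{Big}(g)}\operatorname{diam}_U\langle g\rangle<\infty$. See [DHS1, Section 6] and [DHS2, Theorem 3.1].

## 4. Proof of (A)

Suppose a finite-index subgroup $G_0\le G$ is a subgroup of an HHG $\Lambda$. In this section distances are measured in $\Lambda$.

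If $c$ centralises a subgroup $K$, then $cK=Kc$ is at finite Hausdorff distance from $K$. So $c$ permutes the domains on which $K$ is unbounded, and hence permutes $\mathcal E(K)$.

For pairwise orthogonal sets of domains, write $\mathcal U\le\mathcal W$ if each member of $\mathcal U$ is nested in a member of $\mathcal W$. Put

$$\mathrm{ht}(\mathcal U)=\sum_{U\in\mathcal U}(E+1)^{\mathrm{level}(U)} .$$

This function is bounded. It is also strictly increasing: the members of $\mathcal U$ nested in a given $W\in\mathcal W$ are either $W$ alone, or at most $E$ domains of smaller level.

Apply Lemma 2.4 to $\Theta(I)=\mathcal E(\langle L\cap G_0:L\in I\rangle)$. We obtain commuting subgroups $K,Z\le\Lambda$, with $K$ free and nonabelian, such that $\mathcal E(K)\le\mathcal E(Z)$.

The group $K$ permutes the finite set $\mathcal E(Z)$. So we can choose $g,k\in K$ that fix each of its members and freely generate a free group of rank two. Similarly, a finite-index subgroup $Z'\le Z$ fixes each member of $\mathcal E(Z)\cup\mathrm{Big}(g)$. It has unbounded orbits in $\mathcal CW$ for each $W\in\mathcal E(Z)$.

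Every $U\in\mathrm{Big}(g)$ is nested in some $W\in\mathcal E(Z)$. If $U\ne W$, then $Z'$ preserves $\rho^U_W$ and so has bounded orbits in $\mathcal CW$, which is false. Thus $\mathrm{Big}(g)\subseteq\mathcal E(Z)$.

Fix $W\in\mathrm{Big}(g)$ and let $o=\pi_W(1)$. The group $Z'$ commutes with the loxodromic $g$. By the Morse lemma, $Z'o$ lies in a bounded neighbourhood of $\langle g\rangle o$. This orbit is unbounded, and $d(z^{-1}o,g^{-n}o)=d(zo,g^no)$ for $z\in Z'$. Hence there are $n_i\to+\infty$ with $g^{n_i}o$ at bounded distance from $Z'o$.

The element $k$ moves every point of $Z'o$ by exactly $d(o,ko)$. So it moves $o$ and all the $g^{n_i}o$ by a bounded amount. By hyperbolicity it does the same to the quasigeodesics between them. Therefore $\sup_{n\ge0}d_W(g^n,kg^n)<\infty$.

If $U\notin\mathrm{Big}(g)$, then $k^{-1}U\notin\mathrm{Big}(g)$, and

$$d_U(g^n,kg^n)\le d_U(g^n,1)+d_U(1,k)+d_{k^{-1}U}(1,g^n).$$

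By (G2) and (F1), this is bounded independently of $U$ and $n$.

By (F4), the elements $g^{-n}kg^n$ with $n\ge0$ have bounded length in the finitely generated group $\Lambda$. They are pairwise distinct, which is a contradiction. ∎

## 5. Hierarchical structures respect the products $g(H\times B)$

Being an HHS is a quasi-isometry invariant [BHS2, Proposition 1.10]. So, to prove (B), we assume in Sections 5 and 6 that $(G,d)$ has an HHS structure. No equivariance is assumed. Let $\mu$ be its coarse median. The symbol $\approx$ means equality up to a uniformly bounded error.

### Asymptotic cones

Fix a nonprincipal ultrafilter and scales $D_n\to\infty$. Let $M$ be the set of all sequences in $G$, with distance $\lim d/D_n\in[0,\infty]$, modulo distance zero. A coarse median on $G$ makes $M$ a median algebra. The finite-distance components of $M$ are convex, and they are the asymptotic cones of $G$.

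We use some standard facts about median algebras [Bo2]. A *halfspace* is a convex set with convex complement, and distinct points are separated by a halfspace. Three pairwise crossing halfspaces force the rank to be at least 3. The convex hull of a cube is the product of the intervals spanned by its edges at one corner.

We also use two results of Bowditch.

- **(M1)** For a coarse median of rank at most $r$ on a geodesic space, every asymptotic cone is, after a bilipschitz change of metric, a complete median metric space of rank at most $r$. Its compact subsets have dimension at most $r$. See [Bo2, Theorems 2.2 and 2.3] and [Bo3, Theorem 6.9].
- **(M2)** Let $T_1,T_2$ be $\mathbb R$-trees in which every point has valence at least 3. A continuous injection with closed image from $T_1\times T_2$ into a complete median metric space of rank 2 is a median homomorphism [Bo3, Proposition 4.8].

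Applying (M1) to the cubical median of $X$ shows that no cone of $G$ contains a topological 3-cube. So the cones have rank at most 2 for $\mu$ as well, since the hull of a median 3-cube would contain a product of three arcs.

A *standard flat* is a map $f:\mathbb Z^2\to G$ of the form $f(i,j)=g\,h(i)\,b(j)$, where $h$ and $b$ are geodesic lines in $H$ and $B$. We use the same term for its image.

Let $\Pi$ be a limit of standard flats in a cone. Apply (M2) to the limit of the corresponding cosets of $H\times B$. This shows that $\Pi$ is a median subalgebra isomorphic to $\mathbb R^2$.

Moreover, $\Pi$ is convex. Indeed, the hull of the corners of a rectangle in $\Pi$ is the product of the intervals spanned by two sides. Each of these intervals must have rank one, so it equals the side.

**Proposition 5.1.** *There is $\kappa$ such that, for every standard flat $\Phi$, all $z,z'\in\Phi$ and all $w\in G$, we have $d(\mu(z,z',w),\Phi)\le\kappa$.*

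*Proof.* For a standard flat $f$, $R\in\mathbb N$ and $\xi\in\mathbb Z^2$, put

$$\delta_{f,R}(\xi)=d\big(f(\xi),\ \mu(f(R,R),f(-R,-R),f(\xi))\big).$$

**Step 1.** *There is $C$ such that, for all $f$ and $\xi$, we have $\delta_{f,R}(\xi)\le C$ for all sufficiently large $R$.*

Otherwise there are $f_n$, $\xi_n$ and $R_n\ge n(|\xi_n|+1)$ such that $\delta_n=\delta_{f_n,R_n}$ satisfies $\delta_n(\xi_n)>n$. Let $\varepsilon_nR_n$ be the maximum of $\delta_n$ on the box $[-R_n,R_n]^2$. At scale $R_n$, the limit of the $f_n$ is a median homomorphism. So $\varepsilon_n\to0$ along the ultrafilter.

Choose $\eta_n$ maximising $\delta_n(\eta)-\sqrt{\varepsilon_n}\,|\eta-\xi_n|$ over the box, and put $D_n=\delta_n(\eta_n)$. Then

$$n<D_n\le\varepsilon_nR_n,\qquad|\eta_n-\xi_n|\le\sqrt{\varepsilon_n}R_n,\qquad\delta_n(\eta)\le D_n+\sqrt{\varepsilon_n}\,|\eta-\eta_n|$$

for all $\eta$ in the box. In particular, the distance from $\eta_n$ to the boundary of the box, divided by $D_n$, tends to infinity along the ultrafilter.

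Form $M$ at scale $D_n$. Let $o=(f_n(\eta_n))$, and let $\Pi$ be the limit flat through $o$. Put $c^\pm=(f_n(\pm R_n,\pm R_n))$ and $\gamma=\mu(c^+,c^-,\cdot)$. Then $\gamma$ moves each point of $\Pi$ by at most 1, and it moves $o$ by exactly 1.

For all $z\in M$ and $c\in[c^+,c^-]$ we have $\gamma z\in[z,c]$. Consequently:

$(*)$ A halfspace containing $\gamma z$ but not $z$ contains all of $[c^+,c^-]$.

Take a halfspace $h$ containing $\gamma o$ but not $o$. On each coordinate line of $\Pi$ through $o$, it misses at least one of the two rays. So we can choose $z_1,z_2\notin h$, one on each line, at distance more than 2 from $o$.

Since $\gamma z_i\ne\gamma o$, there is a halfspace $h_i$ containing $\gamma z_i$ but not $\gamma o$. Applying $(*)$ to $h_i$ and its complement gives $z_i\in h_i$ and $o\notin h_i$.

The rectangle spanned by $o,z_1,z_2$ shows that $h_1$ crosses $h_2$. The points $o,z_i,\gamma o,\gamma z_i$ show that $h$ crosses $h_i$. All these points lie in one cone, which contradicts the rank bound.

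**Step 2.** Suppose the proposition fails. Then there are standard flats $f_n$, points $z_n,z_n'$ on them, and points $w_n=\mu(z_n,z'_n,w'_n)$ at distance $D_n\to\infty$ from them.

By Step 1, choose $R_n$ so that $\delta_{f_n,R_n}\le C$ at the parameters of $z_n$, of $z_n'$, and of all points of the flat within $nD_n$ of $w_n$. Form $M$ at scale $D_n$, and define $c^\pm$ as before.

The interval $[c^+,c^-]$ contains $(z_n)$ and $(z'_n)$, so it contains $w=(w_n)$. It also contains the limit flat $\Pi$ in the component of $w$. Note that $w\notin\Pi$.

Let $o$ be the gate of $w$ in the closed convex set $\Pi$, so that $o\in[w,z]$ for all $z\in\Pi$. Take a halfspace $h$ containing $w$ but not $o$. It misses $\Pi$. Every halfspace meeting $[c^+,c^-]$ contains $c^+$ or $c^-$, so we may assume $c^+\in h$.

For $i=1,2$, choose points $z_i^\pm$ on opposite sides of $o$ on the $i$-th coordinate line. Choose halfspaces $h_i^\pm$ containing $z_i^\pm$ but not $o$. These do not contain $w$.

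The halfspaces $h_i^+$ and $h_i^-$ are disjoint. Indeed, the median of a common point with $z_i^+$ and $z_i^-$ would be a common point on the segment $[z_i^-,z_i^+]$, forcing $o$ into one of them. So one of the two contains $c^+$. Call it $h_i$, and call the corresponding point $z_i$.

As before, $h_1$ crosses $h_2$. The points $o,w,z_i,\mu(c^+,w,z_i)$ show that $h$ crosses $h_i$ within the cone of $w$. This again contradicts the rank bound. ∎

**Corollary 5.2.** *There is $M_0$ such that the following hold for every $g\in G$.*

1. *If $\operatorname{diam}_U(gH)>M_0$ and $\operatorname{diam}_W(gB)>M_0$, then $U\perp W$.*
2. *If $\operatorname{diam}_U(gH)>M_0$ and $\operatorname{diam}_W(gH)>M_0$, then $U\not\perp W$.*

*Proof.* By a *segment* we mean a geodesic in $g(H\times B)$ with one coordinate constant. Both trees have valence at least 4, so each segment $[z,z']$ is the intersection of two standard flats. In a product of trees, a point close to two intersecting such flats is close to their intersection. By Proposition 5.1, $\mu(z,z',w)$ is therefore uniformly close to $[z,z']$ for every $w\in G$.

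Suppose two segments $[z',z]$ and $[z,z'']$ concatenate to a geodesic. Then $\mu(z',z,z'')$ is close to both, and hence close to $z$. By (F6):

$(**)$ For every domain $Y$, the point $\pi_Yz$ is uniformly close to a geodesic from $\pi_Yz'$ to $\pi_Yz''$.

We take $M_0$ large compared with all the uniform errors below.

(1) Choose $h\in H$ and $b\in B$ with $d_U(g,gh)>M_0/2$ and $d_W(g,gb)>M_0/2$. Project the rectangle $g,gh,ghb,gb$ to any $\mathcal CY$. Let $\alpha,\alpha'$ be the lengths of the $H$-sides and $\beta,\beta'$ those of the $B$-sides, where $\alpha$ and $\beta$ belong to the sides at $g$.

By $(**)$, one diagonal is $\approx\alpha+\beta\approx\alpha'+\beta'$, and the other is $\approx\alpha+\beta'\approx\alpha'+\beta$. So $\alpha\approx\alpha'$ and $\beta\approx\beta'$. The four-point condition for hyperbolicity then gives $\min(\alpha,\beta)\approx0$.

Thus both $H$-sides are long in $\mathcal CU$ and short in $\mathcal CW$, and the reverse holds for the $B$-sides. In particular $U\ne W$.

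If $U\rightsquigarrow W$, then (F2), applied to the two $H$-sides, gives $\pi_Wg\approx\rho^U_W\approx\pi_W(gb)$. This is false. By symmetry $W\rightsquigarrow U$ also fails, so $U\perp W$.

(2) Suppose $U\perp W$. Choose $z_1,z_2,w_1,w_2\in gH$ with $d_U(z_1,z_2)>M_0$ and $d_W(w_1,w_2)>M_0$. The point $\mu(z_i,w_j,\Psi_U(z_i,w_j))$ is uniformly close to some $e_{ij}\in gH$. By (F5) and (F6), $\pi_Ue_{ij}\approx\pi_Uz_i$ and $\pi_We_{ij}\approx\pi_Ww_j$.

In the tree $gH$, either $[e_{11},e_{12}]$ meets $[e_{21},e_{22}]$, or $[e_{11},e_{21}]$ meets $[e_{12},e_{22}]$. By $(**)$, the first case gives $\pi_Uz_1\approx\pi_Uz_2$, and the second gives $\pi_Ww_1\approx\pi_Ww_2$. Both are false. ∎

## 6. Proof of (B)

For an infinite subgroup $A\le G$, put $A(R)=\{a\in A:d(1,a)\le R\}$. Define $\ell(A)$ to be the least integer $\ell\ge0$ with the following property:

> There is $C$ such that, for every $R$, some translate $gA(R)$ has $\operatorname{diam}_W\le C$ for all domains $W$ of level greater than $\ell$.

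By (F1) and (F4), $1\le\ell(A)\le E$. Conjugate subgroups have the same value of $\ell$, because right multiplication by a fixed element moves points a bounded distance. We will find subgroups along which $\ell$ increases indefinitely.

**Lemma 6.1.** *Let $A$ be infinite and conjugate into $H$. There is $C_1$ such that, for every $R$, there are $g\in G$ and a domain $U$ of level $\ell(A)$ satisfying, for all $z\in gA(R)$,*

$$d_W(z,\rho^U_W)\le C_1\ \text{ if }U\rightsquigarrow W,\qquad d_W(z,g)\le C_1\ \text{ if }W\perp U .$$

*Proof.* Let $\ell=\ell(A)$, with constant $C$. Call a set *$(N,K)$-small* if its diameter is at most $K$ in every domain of level greater than $\ell$, and in all but at most $N$ domains of level $\ell$. Call $N$ *admissible* if, for some $K$, every $A(R)$ has an $(N,K)$-small translate. By minimality of $\ell$, zero is not admissible.

We first show that the number $N_0$ given by (F3) for $C$ is admissible. Suppose not. Then for each $K$ there is $r(K)$ such that no translate of $A(r(K))$ is $(N_0,K)$-small. Choose $K_{N_0},\dots,K_1\ge C$, in this order, so that with $r_i=r(K_i)$ we have

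$$K_i/2\ge E+E\sum_{j>i}r_j .$$

Choose $z_0$ so that $z_0A(\sum r_i)$ has diameter at most $C$ in all levels greater than $\ell$.

Given $z_{i-1}$, more than $N_0$ domains of level $\ell$ have diameter greater than $K_i$ on $z_{i-1}A(r_i)$. Pick one, $U_i$, different from $U_1,\dots,U_{i-1}$. Then pick $z_i\in z_{i-1}A(r_i)$ with $d_{U_i}(z_0,z_i)>K_i/2$. By (F1), $d_{U_i}(z_0,z_{N_0})\ge E$ for every $i$. This contradicts (F3).

Now let $N\ge1$ be the least admissible number, with constant $K\ge E$. By Corollary 5.2(2), we may enlarge $K$ so that no coset $gA$ has diameter greater than $K$ in two orthogonal domains. Since $N-1$ is not admissible, there is $r$ such that no translate of $A(r)$ is $(N-1,K)$-small.

Given $R$, choose an $(N,K)$-small translate $gA(R+r)$. For each $z\in gA(R)$, the subset $zA(r)$ has diameter greater than $K$ in exactly $N$ domains of level $\ell$. These must be the same $N$ domains for all $z$. Let $U$ be one of them.

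If $U\rightsquigarrow W$, apply (F2) to two points of $zA(r)$ with $d_U>K$. This gives $d_W(z,\rho^U_W)\le E+3Er$. If $W\perp U$, then $\operatorname{diam}_W(gA)\le K$. ∎

Put $A_n=\langle F_0,\dots,F_n\rangle\le H$. Since $\ell\le E$, the next proposition gives the contradiction that proves (B).

**Proposition 6.2.** *For every $n\ge1$, we have $\ell(A_{n-1})<\ell(A_n)$.*

*Proof.* By equation (1), applied to the word $yx^{n-1}$, the group $A_n$ is conjugate to

$$A=\langle y^{-1}Fy,\ A_{n-1}\rangle .$$

So $A$ is a finitely generated, nonabelian, undistorted free group, and $\ell(A)=\ell(A_n)$. Let $g_R$ and $U_R$ be given by Lemma 6.1 for $A$. Constants below may depend on $n$, but not on $R$.

Suppose first that $\operatorname{diam}_{U_R}(g_RH)\le M_0$ for arbitrarily large $R$. A domain of level at least $\ell(A)$ either equals $U_R$ or is not nested in $U_R$. So, for these $R$, all such domains have uniformly bounded diameter on

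$$g_RA_{n-1}(R)\subseteq g_RH\cap g_RA(R).$$

Hence $\ell(A_{n-1})<\ell(A)$, as required.

It remains to rule out the case that $\operatorname{diam}_{U_R}(g_RH)>M_0$ for all large $R$. In that case, Corollary 5.2(1) gives $\operatorname{diam}_W(g_RB)\le M_0$ whenever $W\not\perp U_R$. Define

$$\varphi_R:A(R)\times B\to G,\qquad\varphi_R(a,b)=\Psi_{U_R}(g_Ra,g_Rb).$$

By (F5) and Lemma 6.1, for every domain $W$ we have

$$\pi_W\varphi_R(a,1)\approx\pi_W(g_Ra),\qquad\pi_W\varphi_R(1,b)\approx\pi_W(g_Rb),$$

$$d_W\big(\varphi_R(a,b),\varphi_R(a',b')\big)\approx\max\{d_W(g_Ra,g_Ra'),\ d_W(g_Rb,g_Rb')\}.$$

By (F4), the maps $\varphi_R$ are uniform quasi-isometric embeddings, with $\varphi_R(a,1)\approx g_Ra$ and $\varphi_R(1,b)\approx g_Rb$.

Pass to cones at scale $N=\lfloor\sqrt R\rfloor$. We obtain a bilipschitz embedding $\varphi$ of the whole product of $\mathbb R$-trees $A_\infty\times B_\infty$ into a cone of $G$. Equip this cone with the limit of the *cubical* median. By (M2), $\varphi$ is a median homomorphism.

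Let $\alpha=(y^{-1}a_0^Ny)\in A_\infty$ and $\beta=(b_0^N)\in B_\infty$. Both differ from the basepoint $1$. By Lemma 2.1(4), the cubical interval from $g_Ry^{-1}a_0^N$ to $g_Rb_0^N$ is the single path labelled $a_0^{-N}yb_0^N$. Therefore

$$[\varphi(\alpha,1),\varphi(1,\beta)]\subseteq\varphi\big(A_\infty\times\{1\}\ \cup\ \{1\}\times B_\infty\big).$$

But $(\alpha,\beta)$ lies between $(\alpha,1)$ and $(1,\beta)$, so this interval contains $\varphi(\alpha,\beta)$. This contradicts the injectivity of $\varphi$. ∎

## 7. Proof of (D)

An element is *generalised loxodromic* if it is loxodromic in some acylindrical action on a hyperbolic space. Suppose $g\mathfrak h^+\subsetneq\mathfrak h^+$ for a halfspace $\mathfrak h^+$ of $X$ bounded by $\mathfrak h$. Suppose also that, for some $m>0$, no hyperplane crosses both $\mathfrak h$ and $g^m\mathfrak h$. Then $g$ is contracting [CS, Lemma 6.2]. It is therefore loxodromic in some cobounded acylindrical action, by [Si] and [Os, Theorem 1.4].

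**Lemma 7.1.** *For every $n\ge1$ there is such an element $g$ with $g^n\in x^nC_G(F)$.*

*Proof.* Identify $T$ with the horizontal tree of $P$ through $1$. Let $Y\subset T$ be the tree $H$ together with the edges $(h,hq_1)$ for $h\in H$.

By Lemma 2.2, some $\sigma\in S$ sends the path $x^{n+3}$ in $T$ to the path $yx^nyx$. Put $\tau=y^{-1}\sigma x\sigma^{-1}y$. It translates by 2 along an axis containing the path labelled $yx^nyx$ that starts at $y^{-1}$. This axis passes through $1$ and leaves $Y$ in both directions. So $Y\cap\tau^NY=\emptyset$ in $T$ for some $N>0$.

Put $g=u\tau$. For $0\le i<n$ we have $\tau x^i\in x^{i+1}S$, and so $gx^i\in x^{i+1}C_G(F)$. Hence $g^n\in x^nC_G(F)$.

Let $\mathfrak h$ be the hyperplane dual to $(1,u)$, and let $\mathfrak h^+$ be its halfspace containing $u$. The relations and the link give the following facts.

- All edges dual to $\mathfrak h$ are labelled $u$ or $v$ and point into $\mathfrak h^+$. No two translates of $\mathfrak h$ cross.
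- The side of the carrier of $\mathfrak h$ through $u$ lies in $uP$, since all neighbours of $u^{-1}$ and $v^{-1}$ in the link are horizontal.
- The side through $1$ meets $P$ exactly in $Y$, and each edge $e$ of $Y$ is parallel to $ue$.

The subcomplex $uP=gP$ touches $\mathfrak h$ on its positive side and $g\mathfrak h$ on its negative side. So $g\mathfrak h^+\subsetneq\mathfrak h^+$.

A hyperplane that crosses two intersecting convex subcomplexes crosses their intersection. Thus any hyperplane crossing both $\mathfrak h$ and $g\mathfrak h$ crosses $gY$.

Suppose some hyperplane crosses $\mathfrak h$ and $g^{N+1}\mathfrak h$. It then crosses all the intermediate translates. So for $1\le i\le N+1$ it is dual to $g^ie_i$ for some edge $e_i$ of $Y$. For $i\le N$ it is dual to both $g^iue_i$ and $g^iu\tau e_{i+1}$, so $e_i=\tau e_{i+1}$ in $T$. Thus $e_1\subset Y\cap\tau^NY$, a contradiction. ∎

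Now let $G$ act acylindrically on a hyperbolic space. A subgroup that is a direct product of two infinite groups has bounded orbits [Os, Theorem 1.1 and Section 7]. This applies to $H\times B$, which contains $x$, and to $F\times C_G(F)$.

So the element $g$ of Lemma 7.1 has stable translation length $O(1/n)$. In an acylindrical action, the translation lengths of loxodromic elements are bounded away from zero [Bo1, Lemma 2.2]. Hence $g$ is not loxodromic when $n$ is large. A largest acylindrical action would make all these elements loxodromic, so none exists. ∎

## References

- [BDR] I. Bondarenko, D. D'Angeli, E. Rodaro, *The lamplighter group $\mathbb Z_3\wr\mathbb Z$ generated by a bireversible automaton*, Comm. Algebra 44 (2016).
- [BHS1] J. Behrstock, M. Hagen, A. Sisto, *Hierarchically hyperbolic spaces I*, Geom. Topol. 21 (2017).
- [BHS2] J. Behrstock, M. Hagen, A. Sisto, *Hierarchically hyperbolic spaces II*, Pacific J. Math. 299 (2019).
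- [Bo1] B. Bowditch, *Tight geodesics in the curve complex*, Invent. Math. 171 (2008).
- [Bo2] B. Bowditch, *Coarse median spaces and groups*, Pacific J. Math. 261 (2013).
- [Bo3] B. Bowditch, *Large-scale rigidity properties of the mapping class groups*, Pacific J. Math. 293 (2018).
- [Bu] J. Burling, *On coloring problems of families of polytopes*, PhD thesis, University of Colorado, 1965.
- [CH] V. Chepoi, M. Hagen, *On embeddings of CAT(0) cube complexes into products of trees via colouring hyperplanes*, J. Combin. Theory Ser. B 103 (2013).
- [CS] P.-E. Caprace, M. Sageev, *Rank rigidity for CAT(0) cube complexes*, Geom. Funct. Anal. 21 (2011).
- [DHS1] M. Durham, M. Hagen, A. Sisto, *Boundaries and automorphisms of hierarchically hyperbolic spaces*, Geom. Topol. 21 (2017).
- [DHS2] M. Durham, M. Hagen, A. Sisto, Correction to [DHS1], Geom. Topol. 24 (2020).
- [DP] J. Davies, H. Petyt, *CAT(0) square complexes that do not embed into finite products of trees*, arXiv:2609.17285.
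- [FS] E. Fioravanti, A. Sisto, *On uniqueness of coarse median structures*, arXiv:2502.13865.
- [Ge] A. Genevois, *Beyond graph products and cactus groups: quandle products of groups*, arXiv:2505.09194.
- [HS] M. Hagen, T. Susse, *On hierarchical hyperbolicity of cubical groups*, Israel J. Math. 236 (2020).
- [Os] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).
- [PS] H. Petyt, D. Spriano, *Unbounded domains in hierarchically hyperbolic groups*, Groups Geom. Dyn. 17 (2023).
- [Sh] S. Shepherd, *A cubulation with no factor system*, arXiv:2208.10421.
- [Si] A. Sisto, *Contracting elements and random walks*, J. Reine Angew. Math. 742 (2018).
- [Wi] D. Wise, *Complete square complexes*, Comment. Math. Helv. 82 (2007).
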